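\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbb{R}}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Blow-up for the supercritical ZK equation]
{Blow-up for the mass-supercritical Zakharov--Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cylindrically symmetric solutions of negative energy of the focusing generalized Zakharov--Kuznetsov equation blow up in finite or infinite time when $d\ge3$ and $1+\frac4{d-1}\le p\le 1+\frac4{d-2}$. This covers the modified equation in $\R^3$, and the conclusion extends up to the ground state threshold. For a range of powers in each dimension $d\ge4$, which contains the quadratic equation in $\R^6$, we prove that the lifespan is finite.
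\end{abstract}

\maketitle

\section{Introduction}

Zakharov and Kuznetsov \cite{ZakKuz} proposed a multidimensional version of the Korteweg--de Vries equation as a model for ion-acoustic waves in a strongly magnetized plasma. With a general focusing power it reads
\begin{equation}\label{ZK}
\partial_tu+\partial_x\bigl(\Delta u+f(u)\bigr)=0,\qquad (x,y)\in\R\times\R^{d-1},
\end{equation}
where $u$ is real valued, $\Delta$ is the Laplacian of $\R^d$, and
$$f(u)=|u|^{p-1}u\quad\hbox{or}\quad f(u)=|u|^p.$$
The original equation is $f(u)=u^2$, and $f(u)=u^3$ is called the modified equation. The flow conserves the mass and the energy,
\begin{equation}\label{ME}
M(u)=\int_{\R^d}u^2,\qquad E(u)=\frac12K(u)-\frac1{p+1}V(u),
\end{equation}
where $K(u)=\int|\nabla u|^2$ and $V(u)=\int uf(u)$. The equation is mass-critical for $p=1+4/d$ and energy-critical for $p=1+4/(d-2)$.

The nonlinear Schr\"odinger equation (NLS) has the same mass and energy. For that equation, when $p\ge1+4/d$, negative energy forces blow-up for data of finite variance (Glassey \cite{Gla}) and, under restrictions on $p$, for symmetric data (Ogawa and Tsutsumi \cite{OgaTsu}, Martel \cite{Mar}). The same behavior is expected for \eqref{ZK}; see the computations of Klein, Roudenko and Stoilov \cite{KleRouSto}. But Glassey's identity has no known counterpart for \eqref{ZK}, and blow-up in the mass-supercritical case is a long-standing open problem.

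The known blow-up results are perturbative, and concern solutions close to a rescaled solitary wave at or near the mass-critical power. For $d=1$ and $p=5$ they go back to Merle \cite{Mer}, who obtained blow-up in finite or infinite time, and to Martel and Merle \cite{MarMer}, who obtained a finite time. For $d=1$ and $p$ slightly larger than $5$, see Koch \cite{Koc} and Lan \cite{Lan}. For $d=2$ and $p=3$, Farah, Holmer, Roudenko and Yang \cite{FarHolRouYan} proved blow-up in finite or infinite time, and the dynamics were then described by Bozgan, Ghoul, Masmoudi and Yang \cite{BozGhoMasYan} and by Chen, Lan and Yuan \cite{CheLanYua}. For $d=2,3$ and $p>1+4/d$, de Bouard \cite{Bou} showed that the solitary waves are orbitally unstable. To our knowledge, for $d\ge2$ and $p>1+4/d$ no solution of \eqref{ZK} was known to blow up, or even to be unbounded in $H^1$.

In this paper we give a blow-up criterion for large data. We assume throughout that
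\begin{equation}\label{Range}
d\ge3,\qquad 1+\frac4{d-1}\le p\le1+\frac4{d-2}.
\end{equation}
A \emph{solution} on an interval $I$ is a function $u\in C(I,H^1(\R^d))$ which satisfies \eqref{ZK} in the sense of distributions and conserves $M$ and $E$. A function is \emph{cylindrical} if it depends on $y$ only through $|y|$. No symmetry or decay in $x$ is required.

Let $C_*$ be the best constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\int_{\R^d}|u|^{p+1}\le C_*M(u)^{\nu}K(u)^{\mu},\qquad \mu=\frac{d(p-1)}4>1,\quad \nu=\frac{p+1}2-\mu\ge0,
\end{equation}
and, for $M>0$, set
\begin{equation}\label{Thresholds}
K_*(M)=\Bigl(\frac{2\mu}{p+1}C_*M^\nu\Bigr)^{-\frac1{\mu-1}},\qquad E_*(M)=\frac{\mu-1}{2\mu}K_*(M).
\end{equation}
When $p<1+4/(d-2)$, these are the values of $K$ and $E$ at the ground state solitary wave of mass $M$; see Weinstein \cite{Wei}. When $p=1+4/(d-2)$ they do not depend on $M$, and are the values at the stationary Aubin--Talenti solution. Our condition on the data is
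\begin{equation}\label{Cond}
E(u_0)<E_*(M(u_0)),\qquad K(u_0)>K_*(M(u_0)).
\end{equation}
Every nonzero $u_0$ with $E(u_0)\le0$ satisfies \eqref{Cond}; see Lemma \ref{LemVar}.

\begin{theorem}\label{ThmGrow}
Assume \eqref{Range}. There exists $\theta=\theta(d,p)>0$ with the following property. If $u_0\in H^1$ satisfies \eqref{Cond}, then there is $c>0$ such that every cylindrical solution of \eqref{ZK} on an interval $[0,T]$ with $u(0)=u_0$ obeys
\begin{equation}\label{Growth}
\sup_{0\le t\le T}\|u(t)\|_{H^1}\ge c\,T^\theta.
\end{equation}
\end{theorem}

The modified equation in three dimensions sits at the lower endpoint of \eqref{Range}. For it we obtain a sharp alternative.

\begin{corollary}\label{Cor3D}
Let $d=3$ and $f(u)=u^3$. Let $u_0\in H^1$ be nonzero and cylindrical, with $E(u_0)<E_*(M(u_0))$, and let $u$ be the maximal solution, defined on $(T_-,T_+)$.
\begin{itemize}
\item[I.] If $K(u_0)<K_*(M(u_0))$, then $u$ is global and bounded in $H^1$.
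\item[II.] Otherwise, and in particular if $E(u_0)\le0$, $u$ blows up in finite or infinite time. Either $T_+<\infty$ and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T_+$, or $T_+=\infty$ and \eqref{Growth} holds for all $T$. The same is true for negative times.
\end{itemize}
\end{corollary}

Part I is the standard trapping argument, used for \eqref{ZK} in the plane by Farah, Linares and Pastor \cite{FarLinPas}. The new statement is Part II. In higher dimensions we can also rule out blow-up in infinite time.

\begin{theorem}\label{ThmFinite}
Let $d\ge4$ and
\begin{equation}\label{RangeFinite}
1+\frac4{d-1}<p\le\min\Bigl\{\frac52,\,1+\frac4{d-2}\Bigr\}.
\end{equation}
Let $u$ be a cylindrical solution of \eqref{ZK} on an interval $I\ni0$ such that $u(0)$ satisfies \eqref{Cond}. Then $|I|\le T_0$, where $T_0<\infty$ depends only on $d$, $p$, $M(u)$ and $E(u)$.
\end{theorem}

For the original quadratic nonlinearity, Herr and Kinoshita \cite{HerKin2} proved that small data lead to global solutions in high dimensions. In the energy-critical dimension this fails for large data.

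\begin{corollary}\label{Cor6D}
Let $d=6$, $f(u)=u^2$ and $s>1$. If $u_0\in H^s(\R^6)$ is cylindrical and satisfies \eqref{Cond}, then the maximal $H^s$ solution blows up in finite time in both time directions.
\end{corollary}

\begin{remark}
Let $p<1+4/(d-2)$ and let $Q$ be a ground state. For $\ell>1$, the function $u_0=\ell^{d/2}Q(\ell\,\cdot)$ has the mass of $Q$, and
$$K(u_0)=\ell^2K(Q),\qquad E(u_0)=\tfrac12\bigl(\ell^2-\mu^{-1}\ell^{2\mu}\bigr)K(Q)<E(Q).$$
Hence \eqref{Cond} holds for data arbitrarily close to $Q$ in $H^1$, and the solitary waves are unstable by blow-up in the sense of the results above. They also show that the threshold $E_*$ cannot be raised when equality is allowed in the second condition of \eqref{Cond}.
\end{remark}

\begin{remark}
We do not prove that the blow-up time is finite when $d=3$. We have no result without cylindrical symmetry, for $1+4/d<p<1+4/(d-1)$, or for $d\le2$. For noninteger $p$, the theorems are a priori statements which apply to any solution, and we make no claim about local existence.
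\end{remark}

We now describe the argument. Its starting point is an idea from the work of Pausader and Shao \cite{PauSha} on the fourth-order Schr\"odinger equation, which also appears in Pausader \cite{Pau}. Without Galilean invariance one cannot bring a localized solution to rest, and its unknown velocity enters the virial identity. They remove this term by taking the virial in a direction orthogonal to the motion. Inui and Nishimura \cite{InuNis} and Inui, Komada and Nishimura \cite{InuKomNis} recently used such projected identities to prove scattering for focusing Schr\"odinger models, under a lower bound on $p$ of the same nature as in \eqref{Range}. Transverse virial identities are also behind the blow-up results of Saut \cite{Sau} and Liu \cite{Liu} for generalized Kadomtsev--Petviashvili equations.

A concentrating solution of \eqref{ZK} travels along the $x$-axis at a speed which we cannot control. We therefore dilate only in $y$. With $\Lambda=y\cdot\nabla_y+\frac{d-1}2$, one finds formally
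\begin{equation}\label{Formal}
\frac{d}{dt}\,\frac12\int(\Lambda u)\,\partial_x^{-1}u=P(u):=\int|\nabla_yu|^2-\frac{(d-1)(p-1)}{2(p+1)}V(u).
\end{equation}
The left side is invariant under translations in $x$, so there is no need to follow the solution. The right side is negative under \eqref{Range} and \eqref{Cond}. Antiderivatives in $x$ are familiar from the instability arguments of Bona, Souganidis and Strauss \cite{BonSouStr} and de Bouard \cite{Bou}, where they are paired with a fixed profile.

Two difficulties remain. The action in \eqref{Formal} is not defined on $H^1$, and, unlike for NLS or the Kadomtsev--Petviashvili equations, we know of no positive quantity of which it is the derivative. We use instead that, at each frequency $\xi$ in $x$, equation \eqref{ZK} is a forced Schr\"odinger equation in $y$, so that the dilation can be truncated differently for each $\xi$. Removing the frequencies $|\xi|\lesssim\eps$ gives Theorem \ref{ThmGrow}. For Theorem \ref{ThmFinite} we remove the region $|\xi|\lesssim\eps|y|^{5/3}$, which shrinks near the axis. With this choice the nonlinear error is at most a small multiple of $1+K(u)$, while the action is $O(K(u)^{5/6})$. The result is a superlinear differential inequality, as in the work of Boulenger and Lenzmann \cite{BouLen} on the biharmonic equation.

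Section \ref{SecNot} collects the estimates for cylindrical functions and the variational bound on $P$. The truncated action is studied in Section \ref{SecVir}. Theorem \ref{ThmGrow} and Corollary \ref{Cor3D} are proved in Section \ref{SecGrow}, and Theorem \ref{ThmFinite} and Corollary \ref{Cor6D} in Section \ref{SecFinite}.

\section{Notations and some preliminary results}\label{SecNot}

Constants in $\lesssim$ depend only on $d$ and $p$, unless other parameters are shown as subscripts. We write $n=d-1$, $r=|y|$, and
$$\gamma=\frac{n(p-1)}4,\qquad \omega=\frac12-\frac1{p+1},\qquad \sigma=\frac{d+2-p(d-2)}2.$$
By \eqref{Range},
\begin{equation}\label{Exponents}
\gamma\ge1,\qquad \sigma\ge0,\qquad p\le5,\qquad 2\le(n-1)(p-1)\le4.
\end{equation}
We split $K=K_x+K_y$, with $K_x=\|\partial_xu\|_{L^2}^2$ and $K_y=\|\nabla_yu\|_{L^2}^2$. Then
\begin{equation}\label{PandE}
P(u)=K_y-\frac{2\gamma}{p+1}V=2\gamma E-\gamma K_x-(\gamma-1)K_y.
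\end{equation}
The unitary Fourier transform in $x$ alone is denoted by $\hat u(\xi,y)$. For complex functions on $\R^n$ we put $(a,b)=\mathrm{Re}\int a\bar b\,dy$, and we use the same symbol for the duality between $H^1$ and $H^{-1}$.

We quote two local existence results. Equation \eqref{ZK} is locally well-posed in $H^s(\R^3)$ for $f(u)=u^3$ and $s>1/2$, by Gr\"unrock \cite{Gru}. It is locally well-posed in $H^s(\R^d)$ for $f(u)=u^2$, $d\ge3$ and $s>(d-4)/2$, by Herr and Kinoshita \cite{HerKin}. In both cases the time of existence is bounded below in terms of $\|u_0\|_{H^s}$. The solutions are limits of smooth ones, so they conserve $M$ and $E$ when $s\ge1$. By uniqueness, they are cylindrical if $u_0$ is. These results are used only in the two corollaries.

\subsection{Cylindrical functions}
For a cylindrical $u\in H^1(\R^d)$, define three radial functions on $\R^n$ by
$$U(y)=\|u(\cdot,y)\|_{L^2(\R)},\quad G(y)=\|\nabla_yu(\cdot,y)\|_{L^2(\R)},\quad W(y)=\|\partial_xu(\cdot,y)\|_{L^2(\R)}.$$
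The squares of their $L^2(\R^n)$ norms are $M$, $K_y$ and $K_x$, and $|\nabla U|\le G$. Since $\sup_x|u|^2\le UW$, we have
\begin{equation}\label{OneD}
\int_\R|u(x,y)|^s\,dx\le U^{\frac{s+2}2}W^{\frac{s-2}2},\qquad s\ge2.
\end{equation}
When $n\ge3$, Hardy's inequality gives
\begin{equation}\label{Hardy}
\|U/r\|_{L^2(\R^n)}\lesssim K^{\frac12}.
\end{equation}

The first lemma is the radial estimate of Strauss \cite{Str} in the cylindrical setting; compare \cite{Mar}.

\begin{lemma}\label{LemStrauss}
For cylindrical $u\in H^1$ and $R\ge1$,
\begin{gather}
U(y)^2\lesssim r^{1-n}(MK)^{\frac12},\label{Strauss}\\
\int_{r\ge R}|u|^{p+1}\,dxdy\lesssim R^{-1}MK^{\frac{p-1}2}.\label{Exterior}
\end{gather}
\end{lemma}

\begin{proof}
We have $U(r)^2\le2\int_r^\infty UG\,ds\le2r^{1-n}\int_0^\infty UG\,s^{n-1}ds$, which gives \eqref{Strauss}. By \eqref{OneD}, the left side of \eqref{Exterior} is at most
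$$\sup_{r\ge R}U^{p-1}\int_{\R^n}U^{\frac{5-p}2}W^{\frac{p-1}2}dy\lesssim R^{-\frac{(n-1)(p-1)}2}(MK)^{\frac{p-1}4}M^{\frac{5-p}4}K^{\frac{p-1}4}.$$
We conclude with \eqref{Exponents}.
\end{proof}

In general $f(u)$ is not in $L^2$, but one power of $r$ compensates for this.

\begin{lemma}\label{LemWeight}
Let $q=(p+1)/p$. For cylindrical $u\in H^1$ and $R\ge1$,
\begin{align}
\|rf(u)\|_{L^2(\{r\le2R\})}&\lesssim R^\sigma\|u\|_{H^1}^p,\label{Weight2}\\
\|rf(u)\|_{L^2_y(\{r\le2R\},L^q_x)}&\lesssim R^{\omega+\sigma}\|u\|_{H^1}^p.\label{WeightQ}
\end{align}
\end{lemma}

\begin{proof}
Up to a null set, $\{r\le2R\}$ is the disjoint union of the sets
$$\Omega=\Omega_{\rho,j}=(j\rho,(j+1)\rho)\times\{\rho<r<2\rho\},\qquad j\in\mathbb Z,\quad \rho=2^{-k}R,\quad k\ge0.$$
On $\Omega$, $u$ is a function of the two variables $(x,r)$ in a square. The planar Sobolev embedding and scaling give
$$\rho^{-\frac d{2p}}\|u\|_{L^{2p}(\Omega)}\lesssim\rho^{1-\frac d2}\|\nabla u\|_{L^2(\Omega)}+\rho^{-\frac d{p+1}}\|u\|_{L^{p+1}(\Omega)}.$$
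Hence
$$\|rf(u)\|_{L^2(\Omega)}\lesssim\rho^\sigma\|\nabla u\|_{L^2(\Omega)}^p+\rho^{\frac\sigma{p+1}}\|u\|_{L^{p+1}(\Omega)}^p.$$
Since $pq=p+1\ge2$ and $H^1\subset L^{p+1}$, it follows that
\begin{equation}\label{SumCubes}
\Bigl(\sum_\Omega\|rf(u)\|_{L^2(\Omega)}^q\Bigr)^{\frac1q}\lesssim R^\sigma\|u\|_{H^1}^p.
\end{equation}
As $q\le2$, this implies \eqref{Weight2}.

Next, $1/q-1/2=\omega$. On the shell $\rho<r<2\rho$, Minkowski's inequality and H\"older's inequality in $x$ give
$$\|rf(u)\|_{L^2_yL^q_x}\le\|rf(u)\|_{L^q_xL^2_y}\le\rho^\omega\Bigl(\sum_j\|rf(u)\|_{L^2(\Omega_{\rho,j})}^q\Bigr)^{\frac1q}.$$
We use \eqref{SumCubes} and sum over $\rho$ to get \eqref{WeightQ}.
\end{proof}

\subsection{The sign of the transverse functional}
For negative energy, the sign of $P$ can be read from \eqref{PandE}. The next lemma extends this up to the ground state. We write $K_*$ and $E_*$ for $K_*(M(u))$ and $E_*(M(u))$.

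\begin{lemma}\label{LemVar}
Let $u\in H^1$ be nonzero, with $E(u)<E_*$. Then $K(u)\ne K_*$, and $K(u)>K_*$ if $E(u)\le0$. Whenever $K(u)>K_*$,
\begin{equation}\label{PNeg}
P(u)\le-2\gamma\bigl(E_*-E(u)\bigr).
\end{equation}
If in addition $\gamma>1$, there is $\delta>0$, depending only on $d$, $p$, $M(u)$ and $E(u)$, such that
\begin{equation}\label{PCoercive}
P(u)\le-\delta\bigl(1+K(u)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=(p-1)/4$, so that $\gamma=na$ and $\mu=a+\gamma$. Set
$$k=\frac K{K_*},\quad k_1=\frac{dK_x}{K_*},\quad k_2=\frac{dK_y}{nK_*},\quad v=\frac{2\mu V}{(p+1)K_*},\quad e=\frac{2\mu(E_*-E)}{K_*}.$$
Then $k_1,k_2,e>0$ and $k=(k_1+nk_2)/d$. By the definition of the energy,
\begin{equation}\label{EnergyId}
v-1=\mu(k-1)+e=a(k_1-1)+\gamma(k_2-1)+e.
\end{equation}
By \eqref{GN} and \eqref{Thresholds}, $v\le k^\mu$. The function $u(s^nx,y/s)$ has the same $M$ and $V$ as $u$. Applying the last inequality to it, with $s$ such that $s^{2n}k_1=s^{-2}k_2$, we get
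\begin{equation}\label{Aniso}
v\le k_1^ak_2^\gamma.
\end{equation}

If $k=1$, then \eqref{EnergyId} gives $v>1$, which contradicts $v\le k^\mu$. If $E\le0$, then $\mu k\le v\le k^\mu$, and so $k>1$.

Suppose now that $k>1$, so that $v>1+e$. We claim that $v-k_2\ge e$. This is clear if $k_2\le1$. If $k_2>1$, let $\Phi(s)=s-1-\log s$. By \eqref{Aniso}, $\log v\le a(k_1-1)+\gamma\log k_2$. Subtracting this from \eqref{EnergyId}, we find
$$\Phi(v)\ge\gamma\Phi(k_2)+e\ge\Phi(k_2)+e.$$
Since $0\le\Phi'\le1$ on $[1,\infty)$, the claim follows. Now $P=\frac ndK_*(k_2-v)$, and we obtain \eqref{PNeg}.

Finally, \eqref{PandE} gives $P\le2\gamma E-(\gamma-1)K$. If $\gamma>1$, a convex combination of this bound, with a small weight, and of \eqref{PNeg} yields \eqref{PCoercive}.
\end{proof}

By continuity and the conservation laws, $K(u(t))-K_*$ cannot change sign along a nonzero solution with $E<E_*$. In particular, if $u(0)$ satisfies \eqref{Cond}, then \eqref{PNeg} holds for $u(t)$ at all times. So does \eqref{PCoercive} when $\gamma>1$, with $\delta$ independent of $t$.

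\section{The orthogonal virial action}\label{SecVir}

\subsection{The identity at a fixed frequency}
Let $u$ be a solution, and put $v=\hat u(\cdot,\xi,\cdot)$ and $g=\widehat{f(u)}(\cdot,\xi,\cdot)$. Since $f(u)\in L^{(p+1)/p}\subset H^{-1}(\R^d)$, for almost every $\xi$ we have $v\in L^2_{loc}(I,H^1(\R^n))$, $g\in L^2_{loc}(I,H^{-1}(\R^n))$ and
\begin{equation}\label{Schr}
\partial_tv=-i\xi\bigl(\Delta_yv-\xi^2v+g\bigr).
\end{equation}
We need the virial identity for \eqref{Schr} at this regularity.

\begin{lemma}\label{LemFixed}
Let $\xi\ne0$, let $B\in C_c^\infty(\R^n,\R^n)$, and let $h=\dv B$. Suppose that $v\in L^2(J,H^1)$ and $g\in L^2(J,H^{-1})$ satisfy \eqref{Schr} on an open interval $J$, and that $Bg\in L^2(J,L^2)$. Then, in the sense of distributions on $J$,
\begin{equation}\label{FixedId}
\frac d{dt}\,\frac12\bigl(B\cdot\nabla v,(i\xi)^{-1}v\bigr)=\mathcal Q_B(v)-(\nabla v,Bg)-\frac12(hv,g),
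\end{equation}
where
$$\mathcal Q_B(v)=\sum_{j,k}\bigl(\partial_jB_k\,\partial_kv,\partial_jv\bigr)+\frac12(v\nabla h,\nabla v).$$
\end{lemma}

\begin{proof}
Let $\Lambda_B=B\cdot\nabla+h/2$. Both $\Lambda_B$ and multiplication by $(i\xi)^{-1}$ are skew-symmetric for $(\cdot,\cdot)$, and they commute. Hence the form $(\Lambda_Bv,(i\xi)^{-1}w)$ is symmetric. On the diagonal it equals $(B\cdot\nabla v,(i\xi)^{-1}v)$. For smooth $v$, an integration by parts gives $(\Lambda_Bv,v)=0$ and $(\Lambda_Bv,-\Delta v)=\mathcal Q_B(v)$.

Let $S_\tau$ be convolution in $y$ with a radial mollifier at scale $\tau$. Applying $S_\tau$ to \eqref{Schr}, we obtain
$$\frac d{dt}\,\frac12\bigl(B\cdot\nabla S_\tau v,(i\xi)^{-1}S_\tau v\bigr)=\mathcal Q_B(S_\tau v)-(\Lambda_BS_\tau v,S_\tau g).$$
Only the last term needs care as $\tau\to0$. We write
$$(\Lambda_BS_\tau v,S_\tau g)=(\nabla S_\tau^2v,Bg)+\frac12(hS_\tau^2v,g)+\bigl([S_\tau,\Lambda_B]S_\tau v,g\bigr).$$
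By Friedrichs' lemma, $[S_\tau,\Lambda_B]$ is bounded on $H^1$ uniformly in $\tau$, and tends to $0$ strongly. Dominated convergence in $t$ gives \eqref{FixedId}.
\end{proof}

\subsection{The truncated action}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Given $0<\kappa\le1$, fix a smooth nondecreasing function $\psi$ on $(0,\infty)$ and a number $s_0=s_0(\kappa)>0$ such that
\begin{equation}\label{Psi}
\psi=0\ \hbox{on}\ (0,s_0],\qquad\psi=1\ \hbox{on}\ [1,\infty),\qquad|s\partial_s\psi|+|(s\partial_s)^2\psi|\le\kappa.
\end{equation}
One can take $\psi(s)=\vartheta(L^{-1}\log s)$, with a fixed step function $\vartheta\in C^\infty$ and $L$ large. Let $R\ge1$ and $\eps>0$, and let either $\beta=0$, or $\beta=5/3$ and $n\ge3$. Set
\begin{equation}\label{Cutoff}
\lambda(r)=\eps r^\beta,\qquad\Theta(\xi,r)=\chi\Bigl(\frac rR\Bigr)\psi\Bigl(\frac{|\xi|}{\lambda(r)}\Bigr),\qquad B_\xi(y)=\Theta(\xi,r)\,y.
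\end{equation}
For each $\xi\ne0$, $\Theta$ is constant near $r=0$, so $B_\xi\in C_c^\infty$. The orthogonal virial action is
\begin{equation}\label{DefA}
A(t)=\frac12\int_\R\bigl(B_\xi\cdot\nabla_y\hat u(t,\xi),(i\xi)^{-1}\hat u(t,\xi)\bigr)\,d\xi.
\end{equation}

\begin{proposition}\label{PropVir}
Let $u$ be a cylindrical solution of \eqref{ZK} on $I$. Then $A$ is locally Lipschitz on $I$, and
\begin{equation}\label{BoundA}
|A|\lesssim_\kappa\int_{r\le2R}\frac r{\lambda(r)}\,UG\,dy.
\end{equation}
There is $C=C(d,p)$ such that, for every $1\le q\le2$ and almost every $t$,
\begin{equation}\label{BoundDA}
A'\le P(u)+C\Bigl(\beta\kappa K+R^{-1}(MK)^{\frac12}+R^{-1}MK^{\frac{p-1}2}+L_q\Bigr),
\end{equation}
where
\begin{equation}\label{DefL}
L_q=\int_{r\le2R}(rG+U)\,\lambda(r)^{\frac1q-\frac12}\,\|f(u(\cdot,y))\|_{L^q(\R)}\,dy.
\end{equation}
\end{proposition}

\begin{proof}
On the support of $\Theta$ we have $|\xi|\ge s_0\lambda(r)$. The Cauchy--Schwarz inequality in $\xi$ then gives \eqref{BoundA}. Using \eqref{Hardy} when $\beta>0$, we also see that $A$ is a bounded quadratic form on $H^1$. So $A$ is continuous in $t$.

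Let $h_\xi=\dv_yB_\xi=n\Theta+r\partial_r\Theta$. From \eqref{Psi} and \eqref{Cutoff},
\begin{equation}\label{Symbols}
0\le\Theta\le1,\qquad\partial_r\Theta\le0,\qquad|h_\xi|\lesssim1,\qquad|\nabla_yh_\xi|\lesssim\frac{\beta\kappa}r+\frac1R.
\end{equation}

{\bf Step 1. Integration in $\xi$.} With $v$ and $g$ as in \eqref{Schr}, $B_\xi g$ is the product of $\psi(|\xi|/\lambda)$ and the partial Fourier transform of $\chi(r/R)\,yf(u)$. By \eqref{Weight2}, it is in $L^2_{\xi,y}$, locally uniformly in $t$. Thus Lemma \ref{LemFixed} applies with $B=B_\xi$ for almost every $\xi$.

Each term on the right side of \eqref{FixedId} is integrable in $\xi$, locally uniformly in $t$. For the second term this follows from what we have just seen. For the first and third it follows from \eqref{Symbols}, together with Hardy's inequality when $\beta>0$. Indeed, these show that $h_\xi\hat u$ is the partial Fourier transform of a function in $H^1(\R^d)$, which can be paired with $f(u)\in H^{-1}(\R^d)$. By Fubini's theorem and Parseval's identity, $A$ is locally Lipschitz and
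\begin{equation}\label{Exact}
A'=\int_\R\mathcal Q_{B_\xi}(\hat u(\xi))\,d\xi-\int_{\R^d}(\widetilde\Lambda u)f(u)\,dxdy.
\end{equation}
Here $\widetilde\Lambda u$ is the function whose partial Fourier transform is $\Lambda_{B_\xi}\hat u$. It is real, since $B_\xi$ is even in $\xi$. The last integral converges absolutely, by \eqref{Weight2} and the embedding $H^1\subset L^{p+1}$.

{\bf Step 2. The quadratic term.} Since $v$ is radial,
$$\mathcal Q_{B_\xi}(v)=\int(\Theta+r\partial_r\Theta)|\partial_rv|^2\,dy+\frac12(v\nabla h_\xi,\nabla v).$$
By \eqref{Symbols}, $\Theta+r\partial_r\Theta\le1$. Using \eqref{Hardy} when $\beta>0$, we get
\begin{equation}\label{Quad}
\int_\R\mathcal Q_{B_\xi}(\hat u(\xi))\,d\xi\le K_y+C\beta\kappa K+CR^{-1}(MK)^{\frac12}.
\end{equation}

{\bf Step 3. The main nonlinear term.} Let $B^0=\chi(r/R)\,y$ and $h^0=\dv_yB^0$. We write $\widetilde\Lambda u=\Lambda_{B^0}u-w$. If $F(u)=uf(u)/(p+1)$, then $F'=f$, and so
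$$\int(\Lambda_{B^0}u)f(u)=-\int h^0F(u)+\frac12\int h^0uf(u)=\omega\int h^0\,uf(u).$$
To justify the integration by parts, truncate $f$ at height $j$ and let $j\to\infty$, using \eqref{Weight2} for domination. Now $h^0$ is bounded, $h^0=n$ for $r\le R$, and $n\omega=2\gamma/(p+1)$. By \eqref{Exterior},
\begin{equation}\label{Main}
-\int(\Lambda_{B^0}u)f(u)\le-\frac{2\gamma}{p+1}V+CR^{-1}MK^{\frac{p-1}2}.
\end{equation}

{\bf Step 4. The low frequencies.} With $s=|\xi|/\lambda(r)$, we have
$$\hat w=(1-\psi(s))\,\Lambda_{B^0}\hat u+\frac\beta2\,\chi\Bigl(\frac rR\Bigr)s\psi'(s)\,\hat u.$$
Hence $w$ vanishes for $r>2R$. For almost every $y$, the function $\hat w(\cdot,y)$ is supported in $|\xi|\le\lambda(r)$, and $\|w(\cdot,y)\|_{L^2}\lesssim rG+U$. The Parseval, H\"older and Hausdorff--Young inequalities in the variable $x$ give
$$\Bigl|\int_\R wf(u)\,dx\Bigr|\lesssim(rG+U)\,\lambda(r)^{\frac1q-\frac12}\,\|f(u(\cdot,y))\|_{L^q(\R)}.$$
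Thus $|\int wf(u)|\lesssim L_q$. Inserting this bound, \eqref{Quad} and \eqref{Main} in \eqref{Exact}, we obtain \eqref{BoundDA}.
\end{proof}

\section{Proof of Theorem \ref{ThmGrow}}\label{SecGrow}

Here a frequency cutoff which does not depend on $y$ is enough.

\begin{proof}[Proof of Theorem \ref{ThmGrow}]
Let $u$ be a cylindrical solution on $[0,T]$ with data $u_0$, and let
$$N=\max\Bigl\{1,\sup_{0\le t\le T}\|u(t)\|_{H^1}\Bigr\},\qquad\delta=2\gamma\bigl(E_*-E(u_0)\bigr)>0.$$
By Lemma \ref{LemVar} and the remark which follows it, $P(u(t))\le-\delta$ on $[0,T]$. We apply Proposition \ref{PropVir} with $\beta=0$, $\kappa=1$ and $q=(p+1)/p$. Then $\lambda=\eps$ and $1/q-1/2=\omega$.

Since $U\in H^1(\R^n)$ and $p+1\le2d/(d-2)$, we have $\|U\|_{L^{p+1}(\R^n)}\lesssim N$. Together with \eqref{WeightQ}, this gives
\begin{align*}
L_q&\le\eps^\omega\|G\|_{L^2}\|rf(u)\|_{L^2_y(\{r\le2R\},L^q_x)}+\eps^\omega\|U\|_{L^{p+1}}\|f(u)\|_{L^q(\R^d)}\\
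&\lesssim\eps^\omega R^{\omega+\sigma}N^{p+1}.
\end{align*}
We choose $\eps=R^{-1-(\sigma+1)/\omega}$, so that $\eps^\omega R^{\omega+\sigma}=R^{-1}$. Then \eqref{BoundDA} becomes
$$A'\le-\delta+C_1R^{-1}N^{p+1},\qquad C_1=C_1(d,p).$$
With $R=(1+2C_1/\delta)N^{p+1}$, we get $A'\le-\delta/2$ almost everywhere on $[0,T]$. On the other hand, by \eqref{BoundA},
$$|A|\lesssim R\,\eps^{-1}N^2\le R^{3+\frac{\sigma+1}\omega}.$$
Integrating over $[0,T]$, we conclude that
$$T\lesssim_\delta N^{1/\theta},\qquad\frac1\theta=(p+1)\Bigl(3+\frac{\sigma+1}\omega\Bigr).$$
Finally, $\|u(t)\|_{H^1}\ge M(u_0)^{1/2}>0$, so $N\lesssim_{u_0}\sup_t\|u(t)\|_{H^1}$. This proves \eqref{Growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor3D}]
The pair $(d,p)=(3,3)$ satisfies \eqref{Range}. By the local theory recalled in Section \ref{SecNot}, $u$ is a cylindrical solution, and $\|\nabla u(t)\|_{L^2}\to\infty$ at a finite endpoint of $(T_-,T_+)$.

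If $K(u_0)<K_*$, then $K(u(t))<K_*$ throughout, by Lemma \ref{LemVar}, and Part I follows. Otherwise the same lemma gives \eqref{Cond}. If $T_+=\infty$, Theorem \ref{ThmGrow} then applies on every interval $[0,T]$. For negative times we use the solution $u(-t,-x,y)$.
\end{proof}

\section{Blow-up in finite time}\label{SecFinite}

In this section we assume $d\ge4$ and \eqref{RangeFinite}, so that $n\ge3$ and $\gamma>1$. We take $\beta=5/3$ in \eqref{Cutoff}. The point of this choice is that the low-frequency error is now linear in $K$, while the action is sublinear.

\begin{lemma}\label{LemLow}
Let $q=\max\{1,2/p\}$. For cylindrical $u\in H^1$,
\begin{gather}
L_q\lesssim_R\eps^{\frac1q-\frac12}M^{\frac{p-1}2}K,\label{LowLinear}\\
|A|\lesssim_\kappa\eps^{-1}M^{\frac16}K^{\frac56}.\label{Sublinear}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{BoundA}, H\"older's inequality and \eqref{Hardy},
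$$|A|\lesssim_\kappa\eps^{-1}\int U^{\frac13}(U/r)^{\frac23}G\,dy\lesssim\eps^{-1}M^{\frac16}K^{\frac13}K^{\frac12},$$
which is \eqref{Sublinear}. Next, \eqref{Hardy} gives $\|G+U/r\|_{L^2}\lesssim K^{1/2}$. Hence
$$L_q\lesssim\eps^{\frac1q-\frac12}K^{\frac12}X^{\frac12},\qquad X=\int_{r\le2R}r^{2+\beta(\frac2q-1)}\|f(u(\cdot,y))\|_{L^q(\R)}^2\,dy.$$
It suffices to show that $X\lesssim_RM^{p-1}K$. We use \eqref{Strauss} in the form
\begin{equation}\label{StraussPower}
U^{2(p-1)}\lesssim r^{-(n-1)(p-1)}(MK)^{\frac{p-1}2}.
\end{equation}

{\bf Case I.} $p\le2$. Then $q=2/p$ and $\|f(u(\cdot,y))\|_{L^q}=U^p$. By \eqref{StraussPower},
$$X\lesssim(MK)^{\frac{p-1}2}\int_{r\le2R}r^{2+\beta(p-1)-(n-1)(p-1)}U^2\,dy.$$
Since $\beta\ge1$ and $(n-1)(p-1)\le4$, the exponent of $r$ is at least $p-3$. Therefore
$$X\lesssim_R(MK)^{\frac{p-1}2}\int U^{p-1}(U/r)^{3-p}\,dy\lesssim(MK)^{\frac{p-1}2}M^{\frac{p-1}2}K^{\frac{3-p}2}=M^{p-1}K.$$

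{\bf Case II.} $2<p\le5/2$. Then $q=1$, and \eqref{OneD} gives $\|f(u(\cdot,y))\|_{L^1}^2\le U^{p+2}W^{p-2}$. By \eqref{StraussPower},
$$X\lesssim(MK)^{\frac{p-1}2}\int_{r\le2R}r^{2+\beta-(n-1)(p-1)}U^{4-p}W^{p-2}\,dy.$$
In this case \eqref{RangeFinite} forces either $d=4$ and $p\le5/2$, or $d=5$ and $p\le7/3$. In both situations $d(p-1)\le20/3=5+\beta$, which is equivalent to
$$2+\beta-(n-1)(p-1)\ge-(5-2p).$$
The three numbers $p-1$, $5-2p$ and $p-2$ are nonnegative and add up to $2$. So H\"older's inequality and \eqref{Hardy} yield
\begin{align*}
X&\lesssim_R(MK)^{\frac{p-1}2}\int U^{p-1}(U/r)^{5-2p}W^{p-2}\,dy\\
&\lesssim(MK)^{\frac{p-1}2}M^{\frac{p-1}2}K^{\frac{5-2p}2}K^{\frac{p-2}2}=M^{p-1}K.
\end{align*}
This proves \eqref{LowLinear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFinite}]
All the constants below depend only on $d$, $p$, $M(u)$ and $E(u)$. By Lemma \ref{LemVar}, there is $\delta>0$ such that $P(u(t))\le-\delta(1+K(u(t)))$ on $I$. Let $C$ be the constant in \eqref{BoundDA}. We choose the parameters in the following order.

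First, we take $\kappa$ so small that $C\beta\kappa\le\delta/6$. Second, since $(p-1)/2\le1$, we can take $R$ so large that
$$CR^{-1}\Bigl((MK)^{\frac12}+MK^{\frac{p-1}2}\Bigr)\le\frac\delta6(1+K)\qquad\hbox{for all }K\ge0.$$
Third, with $q$ as in Lemma \ref{LemLow}, we have $1/q-1/2>0$. By \eqref{LowLinear}, we can take $\eps$ so small that $CL_q\le\delta K/6$.

With these choices, \eqref{BoundDA} and \eqref{Sublinear} give, for almost every $t\in I$,
$$A'\le-\frac\delta2(1+K)\le-c\,\bigl(1+|A|^{\frac65}\bigr)$$
for some $c>0$. Let $H(a)=\int_0^a(1+|s|^{6/5})^{-1}ds$. The function $H(A(t))$ is locally Lipschitz, and its derivative is at most $-c$. Since $H$ is bounded,
$$|I|\le\frac1c\int_\R\frac{ds}{1+|s|^{6/5}}<\infty.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor6D}]
For $d=6$, condition \eqref{RangeFinite} reads $9/5<p\le2$, so it allows $f(u)=u^2$. The maximal $H^s$ solution given by \cite{HerKin} is a cylindrical solution in our sense. By Theorem \ref{ThmFinite}, its interval of existence is bounded. By the local theory, $\|u(t)\|_{H^s}\to\infty$ at both endpoints.
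\end{proof}

\begin{thebibliography}{99}

\bibitem{BonSouStr} J. L. Bona, P. E. Souganidis and W. A. Strauss, Stability and instability of solitary waves of Korteweg--de Vries type, \emph{Proc. Roy. Soc. London Ser. A} 411 (1987), 395--412.

\bibitem{Bou} A. de Bouard, Stability and instability of some nonlinear dispersive solitary waves in higher dimension, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 126 (1996), 89--112.

\bibitem{BouLen} T. Boulenger and E. Lenzmann, Blowup for biharmonic NLS, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017), 503--544.

\bibitem{BozGhoMasYan} F. Bozgan, T.-E. Ghoul, N. Masmoudi and K. Yang, Blow-up dynamics for the $L^2$ critical case of the 2D Zakharov--Kuznetsov equation, preprint, 2024.

\bibitem{CheLanYua} G. Chen, Y. Lan and X. Yuan, On the near soliton dynamics for the 2D cubic Zakharov--Kuznetsov equations, preprint, 2024.

\bibitem{FarHolRouYan} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, Blow-up in finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation, preprint, 2018.

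\bibitem{FarLinPas} L. G. Farah, F. Linares and A. Pastor, A note on the 2D generalized Zakharov--Kuznetsov equation: local, global, and scattering results, \emph{J. Differential Equations} 253 (2012), 2558--2571.

\bibitem{Gla} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, \emph{J. Math. Phys.} 18 (1977), 1794--1797.

\bibitem{Gru} A. Gr\"unrock, A remark on the modified Zakharov--Kuznetsov equation in three space dimensions, \emph{Math. Res. Lett.} 21 (2014), 127--131.

\bibitem{HerKin} S. Herr and S. Kinoshita, Subcritical well-posedness results for the Zakharov--Kuznetsov equation in dimension three and higher, \emph{Ann. Inst. Fourier} 73 (2023), 1203--1267.

\bibitem{HerKin2} S. Herr and S. Kinoshita, The Zakharov--Kuznetsov equation in high dimensions: small initial data of critical regularity, \emph{J. Evol. Equ.} 21 (2021), 2105--2121.

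\bibitem{InuKomNis} T. Inui, K. Komada and K. Nishimura, Scattering of non-radial solutions for the fourth-order Schr\"odinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity, arXiv:2610.05802.

\bibitem{InuNis} T. Inui and K. Nishimura, Scattering for the quadratic NLS system in $\R^5$ without mass resonance or radial symmetry, arXiv:2609.32364.

\bibitem{KleRouSto} C. Klein, S. Roudenko and N. Stoilov, Numerical study of Zakharov--Kuznetsov equations in two dimensions, \emph{J. Nonlinear Sci.} 31 (2021).

\bibitem{Koc} H. Koch, Self-similar solutions to super-critical gKdV, \emph{Nonlinearity} 28 (2015), 545--575.

\bibitem{Lan} Y. Lan, Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations, \emph{Comm. Math. Phys.} 345 (2016), 223--269.

\bibitem{Liu} Y. Liu, Blow up and instability of solitary-wave solutions to a generalized Kadomtsev--Petviashvili equation, \emph{Trans. Amer. Math. Soc.} 353 (2001), 191--208.

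\bibitem{Mar} Y. Martel, Blow-up for the nonlinear Schr\"odinger equation in nonisotropic spaces, \emph{Nonlinear Anal.} 28 (1997), 1903--1908.

\bibitem{MarMer} Y. Martel and F. Merle, Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation, \emph{J. Amer. Math. Soc.} 15 (2002), 617--664.

\bibitem{Mer} F. Merle, Existence of blow-up solutions in the energy space for the critical generalized KdV equation, \emph{J. Amer. Math. Soc.} 14 (2001), 555--578.

\bibitem{OgaTsu} T. Ogawa and Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation, \emph{J. Differential Equations} 92 (1991), 317--330.

\bibitem{Pau} B. Pausader, Scattering for the defocusing beam equation in low dimensions, \emph{Indiana Univ. Math. J.} 59 (2010), 791--822.

\bibitem{PauSha} B. Pausader and S. Shao, The mass-critical fourth-order Schr\"odinger equation in high dimensions, \emph{J. Hyperbolic Differ. Equ.} 7 (2010), 651--705.

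\bibitem{Sau} J.-C. Saut, Remarks on the generalized Kadomtsev--Petviashvili equations, \emph{Indiana Univ. Math. J.} 42 (1993), 1011--1026.

\bibitem{Str} W. A. Strauss, Existence of solitary waves in higher dimensions, \emph{Comm. Math. Phys.} 55 (1977), 149--162.

\bibitem{Wei} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} 87 (1983), 567--576.

\bibitem{ZakKuz} V. E. Zakharov and E. A. Kuznetsov, On three-dimensional solitons, \emph{Sov. Phys. JETP} 39 (1974), 285--286.

\end{thebibliography}

\end{document}
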